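\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\Rb}{\overline{\mathcal{R}^{\prime}}}
\newcommand{\Cq}{\mathbb{C}_q[W]}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Cone}{Cone}
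\DeclareMathOperator{\Hull}{Hull}

\begin{document}

\title{Simplicity and factoriality of Hecke operator algebras beyond the right-angled case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide, for every Coxeter system and every multi-parameter, whether the Hecke C$^\ast$-algebra is simple and whether it has a unique trace. For irreducible finite rank systems of indefinite type we show that it always has a simple ideal of finite codimension, that the Hecke-von Neumann algebra is the sum of a II$_1$-factor and a finite-dimensional algebra, and we characterize factoriality. In the simple case these C$^\ast$-algebras are completely selfless.
\end{abstract}


\maketitle

\section*{Introduction}

The Hecke algebra of a Coxeter system $(W,S)$ deforms the group algebra of $W$ along a multi-parameter $q=(q_s)_{s\in S}$. Its action on $\ell^2(W)$ generates the Hecke C$^\ast$-algebra $C^\ast_{r,q}(W)$ and the Hecke-von Neumann algebra $\cN_q(W)$, which underlies weighted $L^2$-cohomology \cite{DDJO}, \cite{Davis}. Three basic questions about these algebras are singled out in \cite{Klisse}: when is $C^\ast_{r,q}(W)$ simple, when does it have a unique trace, and when is $\cN_q(W)$ a factor?

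For $q=1$ the answers are known (see \cite{Fendler}, \cite{Harpe}, \cite{Cornulier}). For other parameters, work on non-affine systems has concentrated on right-angled groups and on free products. In the right-angled case Garncarek \cite{Gar} and Raum and Skalski \cite{RS} computed the center of $\cN_q(W)$. Caspers, Klisse and Larsen \cite{CKL} proved simplicity and trace-uniqueness for certain ranges of $q$, and Klisse \cite{Klisse} characterized simplicity in terms of the growth series, with a later extension to graph products \cite{Klisse3}. Free products of abelian Coxeter groups are covered by Dykema's results \cite{Dykema}. Recently Klisse and Pagliero \cite{KP} showed that the simple Hecke C$^\ast$-algebras of $(\mathbb{Z}/2\mathbb{Z})^{\ast n}$ are completely selfless. For general irreducible systems of indefinite (i.e.\ non-spherical, non-affine) type, Marquis and Raum \cite{MR} proved that the algebraic Hecke algebra has trivial center. They suggested that $\cN_q(W)$ should decompose in a similar way as in the right-angled case.

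We answer the three questions without assuming that $W$ is right-angled. Let $\cR$ be the region of convergence of the growth series $\sum_{w\in W}z_w$, let $\cR'$ be the set of multi-parameters obtained from positive points of $\cR$ by inverting some coordinates, and let $\Rb$ be its closure in the set $\mathbb{R}_{>0}^{(W,S)}$ of all multi-parameters. For right-angled systems, the equivalence of (1) and (2) below is the main theorem of \cite{Klisse}.

\begin{theoremA}
Let $(W,S)$ be an irreducible Coxeter system of finite rank and $q\in\mathbb{R}_{>0}^{(W,S)}$. The following are equivalent:
\begin{enumerate}
\item $q\notin\Rb$;
\item $C^\ast_{r,q}(W)$ is simple;
\item $C^\ast_{r,q}(W)$ has a unique tracial state;
\item $C^\ast_{r,q}(W)$ has no character;
\item $C^\ast_{r,q}(W)$ with its canonical trace is completely selfless.
\end{enumerate}
In this case $C^\ast_{r,q}(W)$ has stable rank one and strict comparison.
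\end{theoremA}

\begin{corollary*}
Let $(W,S)$ be any Coxeter system, possibly reducible or of infinite rank. Then $C^\ast_{r,q}(W)$ is simple if and only if it has a unique tracial state, if and only if every irreducible component of $S$ contains a finite set $J$ such that $(q_s)_{s\in J}$ lies outside the set $\Rb$ of $(W_J,J)$.
\end{corollary*}

The second theorem describes the ideals, the traces and the center for all parameters, including the critical ones. It confirms the expectation of Marquis and Raum in finite rank.

\begin{theoremB}
Let $(W,S)$ be an irreducible finite rank Coxeter system of indefinite type and $q\in\mathbb{R}_{>0}^{(W,S)}$.
\begin{enumerate}
\item $\cN_q(W)=M\oplus F$, where $M$ is a II$_1$-factor and $F$ is finite-dimensional. One has $F=0$ if and only if $q\notin\cR'$.
\item $F\subseteq C^\ast_{r,q}(W)$. Hence $C^\ast_{r,q}(W)$ and $\cN_q(W)$ have the same center.
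\item $C^\ast_{r,q}(W)$ has a simple ideal $\cI$ of finite codimension which is weakly dense in $M$. Every closed ideal contains $\cI$ or is contained in $F$.
\item The extreme tracial states of $C^\ast_{r,q}(W)$ are the one coming from $M$ and the finitely many coming from $C^\ast_{r,q}(W)/\cI$.
\end{enumerate}
\end{theoremB}

Unlike in the right-angled case, $F$ need not be abelian (Example \ref{example}). We do not list its summands, and we treat factoriality in finite rank only.

From \cite{Klisse2} and \cite{Klisse} we take the idea of studying Hecke operators together with the projections onto half-spaces of $W$, and of comparing these projections with the growth series. In place of the word combinatorics of right-angled groups we use strongly separated walls. This notion comes from \cite{BC} and \cite{CS}, and is closely related to the rank-one and contracting elements of Coxeter groups studied in \cite{CF}, \cite{CG}, \cite{MWY}. It allows us to run an averaging argument in the style of Powers \cite{Powers}. The operators we average over are not unitary, and the averages converge to multiples of a positive element $h$, which generates $\cI$. The proof that $\cI$ has finite codimension borrows from Sullivan's conformal densities \cite{Sullivan} and from the isolation of representations of Kazhdan groups \cite{Wang}. Selflessness, introduced by Robert \cite{Robert}, is obtained from a criterion of Ozawa \cite{Ozawa}.\\

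\noindent\emph{Structure.} Section \ref{prelim} fixes notation. Section \ref{walls} contains the geometry of walls that we need. In Section \ref{ideal} we construct $\cI$ and decide when it is norm dense or weakly dense. Theorem B is proved in Section \ref{center}. Theorem A and its corollary are proved in Section \ref{simplicity}, which does not depend on Section \ref{center} except for the final example.

\section{Preliminaries and notation}\label{prelim}

\subsection{General notation}
For $U\subseteq W$ we write $U^c:=W\setminus U$, and $P_U$ for the projection of $\ell^2(W)$ onto $\ell^2(U)$. The projection onto the span of all $\delta_v$ with $|v|\geq n$ is $P_{\geq n}$, and $\lambda$ is the left regular representation. Ideals are closed and two-sided unless stated otherwise. The letter $C$ denotes positive constants, which may change from line to line. We often use the row--column estimate
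\begin{equation}\label{rowcol}
\Big\|\sum_i a_ix_ib_i^\ast\Big\|\leq\Big\|\sum_i a_ia_i^\ast\Big\|^{1/2}\,\sup_i\|x_i\|\,\Big\|\sum_i b_ib_i^\ast\Big\|^{1/2}.
\end{equation}

\subsection{Coxeter groups}
Coxeter systems are non-trivial and, except in Corollary \ref{general}, of finite rank. We write $|w|$ for the word length and $d(v,w):=|v^{-1}w|$ for the distance in the Cayley graph. The group $W$ acts on $\mathbb{R}^S$ preserving the form $(\alpha_s|\alpha_t)=-\cos(\pi/m_{st})$, and the vectors $w\alpha_s$ are the \emph{roots}. An irreducible system is of \emph{indefinite type} if the form is not positive semidefinite. Otherwise it is spherical or affine, and $W$ has polynomial growth.

A reflection $r\in W$ determines a pair of opposite roots and a \emph{wall}, the set of edges of the form $\{v,rv\}$. The endpoints of these edges are the \emph{vertices} of the wall. The wall bounds two \emph{half-spaces}, $\{v\mid |rv|<|v|\}$ and its complement, which $r$ interchanges. We put $H_s:=\{v\mid|sv|<|v|\}$ for $s\in S$. A wall \emph{cuts} a set if it separates two of its elements. Two walls \emph{cross} if each cuts both half-spaces of the other. The following facts are standard (see \cite[Chapters 2 and 3]{AB}, \cite[Chapter 4]{BB}, \cite{BH}).
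\begin{itemize}
\item[(W1)] A geodesic from $x$ to $y$ passes once through each wall separating $x$ from $y$, and through no other wall. In particular, half-spaces are convex. One has $d(x,ry)<d(x,y)$ if the wall of $r$ separates $x$ from $y$, and $d(x,ry)>d(x,y)$ otherwise.
\item[(W2)] The walls of roots $\alpha,\beta$ cross if and only if $|(\alpha|\beta)|<1$. Only finitely many numbers in $(-1,1)$ occur as $(\alpha|\beta)$. Bounded subsets of $\mathbb{R}^S$ contain finitely many roots.
\item[(W3)] The Tits cone in $(\mathbb{R}^S)^\ast$ is convex, and the stabilizer of each of its points is generated by reflections. If $f_0$ lies in the open fundamental chamber, the sign of $(vf_0)(\alpha)\neq0$ tells on which side of the wall of $\alpha$ the element $v$ lies.
\end{itemize}
By (W1), a convex set which is cut by a wall contains an edge of that wall. Also, a strictly decreasing sequence $(D_k)_{k\in\mathbb{Z}}$ of half-spaces has empty intersection and union $W$.

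\subsection{Multi-parameter Hecke algebras}
Let $\mathbb{R}_{>0}^{(W,S)}$ be the set of $q\in\mathbb{R}_{>0}^S$ which are constant on conjugate generators. Put
\[
p_s:=q_s^{1/2}-q_s^{-1/2},\qquad T_s:=\lambda_s+p_sP_{H_s},
\]
and $T_w:=T_{s_1}\cdots T_{s_n}$, $q_w:=q_{s_1}\cdots q_{s_n}$ for a reduced expression $w=s_1\cdots s_n$. The $T_w$ span the Hecke algebra $\Cq$ (see \cite[Chapter 19]{Davis}). We have $T_s^2=1+p_sT_s$ and $T_w^\ast=T_{w^{-1}}$, and $T_w\delta_v=\delta_{wv}$ whenever $|wv|=|w|+|v|$. The norm closure and the weak closure of $\Cq$ are
\[
A:=C^\ast_{r,q}(W)\quad\text{and}\quad\cN:=\cN_q(W).
\]
The vector $\delta_e$ defines a faithful tracial state $\tau$ on $\cN$.

Inverting the parameters on some conjugacy classes of generators changes these algebras by a $\tau$-preserving spatial isomorphism (see \cite[Proposition 4.7]{CKL}), and it preserves $\cR'$. \emph{We therefore assume throughout that $q_s\leq1$ for all $s$.} By monotonicity,
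\begin{equation}\label{regions}
q\in\cR'\iff\sum_wq_w<\infty,\qquad q\in\Rb\iff\sum_wt^{|w|}q_w<\infty\ \text{ for all }0<t<1.
\end{equation}
Put $\kappa:=\max_sq_s^{-1/2}$. Since $q_s\leq T_s^2\leq q_s^{-1}$ and $T_{ws}=T_wT_s^{\pm1}$, all $w,g\in W$ satisfy
\begin{equation}\label{compare}
q_w\leq T_wT_w^\ast,\qquad T_{wg}T_{wg}^\ast\leq\kappa^{2|g|}T_wT_w^\ast.
\end{equation}
The set $\Cone(u):=\{v\mid|v|=|u|+|u^{-1}v|\}$ is a finite intersection of half-spaces, and $P_{\Cone(u)}=T_uP_{u^{-1}\Cone(u)}T_u^\ast$. Hence
\begin{equation}\label{cones}
P_{\Cone(u)}\leq T_uT_u^\ast\qquad\text{and}\qquad P_{\geq n}\leq K_n:=\sum_{|w|=n}T_wT_w^\ast.
\end{equation}

Let $\mathcal{U}$ be the Boolean algebra generated by the half-spaces; it contains the finite sets. The operators $P_U\lambda_w$ with $U\in\mathcal{U}$, $w\in W$ span a $\ast$-algebra $\fA_0\supseteq\Cq$, whose norm closure we denote by $\fA$. By induction on $|w|$, the operators $P_UT_w$ also span $\fA_0$.

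The next lemma is known (compare \cite[Lemma 5.3]{CKL}).

\begin{lemma}\label{character}
If $q\in\Rb$, then $T_w\mapsto q_w^{1/2}$ extends to a character of $A$. If $q\in\cR'$, it extends to a normal character of $\cN$.
\end{lemma}

\begin{proof}
For $0<t<1$ the vector $\zeta_t:=\sum_wt^{|w|}q_w^{1/2}\delta_w$ lies in $\ell^2(W)$. Computing on each pair $\{w,sw\}$ gives $\|T_s\zeta_t-q_s^{1/2}\zeta_t\|\leq2(1-t)\|\zeta_t\|$. So the normalized vector states converge to the character as $t\to1$. If $q\in\cR'$ we may take $t=1$.
\end{proof}

\section{Walls in Coxeter groups of indefinite type}\label{walls}

From now until the end of Subsection \ref{selfless}, $(W,S)$ is irreducible and of indefinite type.

\subsection{Strongly separated half-spaces}
We call two disjoint subsets of $W$ \emph{strongly separated} if no wall cuts both of them. For half-spaces we write $D'\Subset D$ if $D'$ and $D^c$ are strongly separated. For cube complexes, an analogue of the next lemma is \cite[Proposition 5.1]{CS}. We give a direct proof.

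\begin{lemma}\label{triple}
There are three pairwise strongly separated half-spaces.
\end{lemma}

\begin{proof}
By the Perron--Frobenius theorem there is $\rho=\sum_s c_s\alpha_s$ with $c_s>0$ and $(\rho|\alpha_s)<0$ for all $s$. As $W$ is infinite, the positive roots $\beta$ form an unbounded set, so $(\rho|\beta)=\sum_sc_s(\alpha_s|\beta)$ is unbounded. Hence there are roots $a,b$ with $|(a|b)|>1$. Choose such a pair so that the span of
\[
\Psi=\Psi(a,b):=\{\beta\text{ a root}\mid(\beta|a)=(\beta|b)=0\}
\]
has minimal dimension.

Let $g$ be the product of the reflections in $a$ and $b$. On the span of $a,b$ it has eigenvalues $\theta^{\pm1}$ with $\theta>1$, and isotropic eigenvectors. So $a_k:=g^ka=\theta^k\eta_++\theta^{-k}\eta_-$ for a basis $\eta_\pm$ of this plane. The walls of $a$ and $b$ do not cross, so they bound disjoint half-spaces $D_0$ and $D'$. Then $gD_0\subsetneq D_0$, and $D_k:=g^kD_0$ is a strictly decreasing sequence, where $D_k$ is bounded by the wall of $a_k$.

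If the wall of a root $\beta$ cuts $D_N$ and $D_{-N}^c$, then it crosses the walls of $a_{\pm N}$. Thus $|(\beta|a_{\pm N})|<1$, which gives $|(\beta|a)|,|(\beta|b)|\leq C\theta^{-N}$. By (W2) both numbers vanish if $N$ is large. Fix such an $N$. Translating by powers of $g$ we obtain, for all $k$:
\begin{equation}\label{orth}
\text{if the wall of $\beta$ cuts $D_{k+2N}$ and $D_k^c$, then }\beta\in\Psi.
\end{equation}

Let $\gamma\notin\Psi$ be a root, say with $(\gamma|\eta_+)\neq0$; the case of $\eta_-$ is symmetric. For all large $k$ we have $|(\gamma|a_k)|>1$, and the wall of $\gamma$ cuts $D_k^c$. It then does not cut $D_k$, so one of its half-spaces lies in $D_k^c$. Now (W2) and \eqref{orth} give $\Psi(\gamma,a_{k+2N})\subseteq\Psi\cap\gamma^\perp$. By minimality, $\gamma$ is orthogonal to $\Psi$.

Thus every simple root lies in $\Psi$ or is orthogonal to $\Psi$. By irreducibility the same alternative holds for all of them. They cannot all lie in $\Psi$, since $(a|a)=1$. So $\Psi$ lies in the radical of the form, which means that $\Psi=\emptyset$. Consequently $D_{k+2N}\Subset D_k$ for all $k$, and any given wall cuts $D_k$ for no large $k$.

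Suppose that $m_{st}<\infty$ for some $s\neq t$. Take $k$ such that no wall of the finite group $\langle s,t\rangle$ cuts $D_k$. The translates of $D_k$ under this group are pairwise disjoint, so those of $D_{k+2N}$ are pairwise strongly separated, and there are at least four. In the remaining case the Cayley graph is a tree, $\#S\geq3$, and three of the $H_s$ will do.
\end{proof}

\subsection{A free semigroup}
Fix pairwise strongly separated half-spaces $E_1,E_2,E_3$ with reflections $r_1,r_2,r_3$. For a word $\omega=i_1\dots i_n$ in $\{1,2,3\}$ without equal neighboring letters put
\[
r_\omega:=r_{i_1}\cdots r_{i_n},\qquad E_\omega:=r_{i_1}\cdots r_{i_{n-1}}E_{i_n}.
\]
Since $r_iE_j\Subset E_i$ for $j\neq i$, we have $E_{\omega j}\Subset E_\omega$. The sets $E_\omega$ and $E_{\omega'}$ are strongly separated if neither word is a prefix of the other.

Put $X:=E_{13}$ and $Y:=E_{23}$, and take a geodesic from some $x_0\in X$ to some $y_0\in Y$. It avoids $E_3$ by convexity. It has a vertex outside $E_1\cup E_2$, because $E_1$ and $E_2$ have different walls. After translating the $E_i$ we may assume that this vertex is $e$. Then
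\begin{equation}\label{gate}
|y^{-1}x|=|y|+|x|\qquad\text{for all }x\in X,\ y\in Y.
\end{equation}
Indeed, suppose that a wall separates $e$ from both $x$ and $y$. It does not separate $e$ from both $x_0$ and $y_0$; say not from $x_0$. Then it cuts $\{x,x_0\}\subseteq X$ and $\{e,y\}\subseteq E_1^c$, contradicting $X\Subset E_1$.

For $i=1,2$ define
\[
g_i:=r_{13i32},\qquad X_i:=E_{13i}\Subset X,\qquad Y_i:=E_{23i}\Subset Y.
\]
Then $g_iY_i^c=X_i$, so $g_i\in X_i$ and $g_i^{-1}\in Y_i$. Let $G_n$ be the set of products $g_{i_1}\cdots g_{i_n}$. For $n\geq1$ and $w=r_\omega\in G_n$ we have $w\in X$, $w^{-1}\in Y$ and $wX=E_{\omega13}\subseteq X$. So $G_n$ has $2^n$ elements and the sets $wX$, $w\in G_n$, are pairwise strongly separated. By \eqref{gate}, word lengths add up in the semigroup $\bigcup_nG_n$. The whole set-up is symmetric under exchanging $X$ with $Y$ and $g_i$ with $g_i^{-1}$.

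We say that $u\in W$ \emph{displaces} a set $U$ if $uU\cap U=\emptyset$. The majority vote in the next proof is the median of a strongly separated triple, as in \cite{CFI}.

\begin{lemma}\label{free}
There is $0<\vartheta<1$ such that for every $u\neq e$ and every $n$, the element $u$ displaces $wX$ for all but at most $C\vartheta^n2^n$ elements $w\in G_n$. The same holds for the sets $w^{-1}Y$.
\end{lemma}

\begin{proof}
Let $Z_1,Z_2,Z_3$ be three of the sets $wX$ with $w\in G_2$. Since $E_{\omega13}\Subset E_\omega$, each of them is strongly separated from the union of the other two. Pick $z_j\in Z_j$, and let $\mathfrak{S}$ be the set of half-spaces containing at least two of the $z_j$. A wall that cuts $Z_1$ does not separate $z_2$ from $z_3$, and likewise for the other indices. So $\mathfrak{S}$ does not depend on the choice of the $z_j$. Hence an element that displaces no $Z_j$ belongs to the stabilizer $\Gamma$ of $\mathfrak{S}$.

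Every wall bounds exactly one member of $\mathfrak{S}$, and at most $d(z_1,z_2)$ members miss $z_1$. Therefore $d(z_1,uz_1)\leq2d(z_1,z_2)$ for $u\in\Gamma$, and $\Gamma$ is finite. Choose $k$ with $\Gamma\cap g_1^kX=\emptyset$ and $\Gamma\subseteq g_1^{-k}X$, and put $g:=g_1^{2k+1}$. Then $g\Gamma\subseteq g_1^{k+1}X\Subset g_1^kX$, so $\Gamma$ and $g\Gamma$ are strongly separated.

We claim that $\Gamma\cap g\Gamma g^{-1}=\{e\}$. An element of this group fixes the points $f:=\sum_{v\in\Gamma}vf_0$ and $gf$ of the Tits cone. As there are countably many roots, there is $c>0$ such that every root on which $f+c\,gf$ vanishes is annihilated by both $f$ and $gf$. The wall of such a root would cut $\Gamma$ and $g\Gamma$. So there is no such root, and the claim follows from (W3).

Hence every $u\neq e$ displaces one of the sets $Z_j$, $gZ_j$. With $L:=2k+3$, it thus displaces $wX$ for some $w\in G_L$. Now choose $w\in G_n$ at random, in blocks of $L$ letters. Given an initial part $w'$, apply the above to $w'^{-1}uw'$. With probability at least $2^{-L}$ the next block $w''$ is such that $u$ displaces $w'w''X\supseteq wX$. So $u$ fails to displace $wX$ with probability at most $(1-2^{-L})^{\lfloor n/L\rfloor}$.
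\end{proof}

\subsection{Shadows}
From now on fix half-spaces $D_3\Subset D_2\Subset D_1\Subset Y$ among the $E_\omega$. Let $r_0$ be the reflection of $D_3$, and put $R:=d(e,D_3)$ and $\varrho:=R+|r_0|$. Call $w\in W$ \emph{good} if $w^{-1}\in D_3$, that is, if $e\in wD_3$. Exactly one of $w$ and $wr_0$ is good; we denote it by $\hat w$. The \emph{shadow} of a good element $w$ is the half-space $\Sh(w):=wD_1^c$, which contains $w$.

\begin{lemma}\label{bottleneck}
For good $w$, every geodesic from $wD_3$ to $\Sh(w)$ passes within distance $R$ of $w$. Consequently,
\begin{equation}\label{overlap}
\sum_{|w|=n}P_{\Sh(\hat w)}\leq CP_{\geq n-\varrho}\qquad\text{for all }n.
\end{equation}
\end{lemma}

\begin{proof}
Translate by $w^{-1}$ and consider a geodesic from $x\in D_3$ to $y\in D_1^c$. Let $o$ be its first vertex outside $D_2$, and $o'\in D_2$ the preceding one. A wall separating $e$ from $o$ is not the wall of $D_2$, so it also separates $e$ from $o'$. By convexity it separates $e$ from $x$ or from $y$. In the first case, it cuts $D_2^c$ and hence does not cut $D_3\ni x$. In the second case, it cuts $D_1^c$ and hence does not cut $D_2\ni o'$. In both cases it separates $e$ from all of $D_3$. Thus $|o|\leq R$.

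If $v\in\Sh(\hat w)$ and $|w|=n$, then a fixed geodesic from $e$ to $v$ has a vertex within distance $\varrho$ of $w$. The length of that vertex lies in $[n-\varrho,n+\varrho]$. This bounds the number of such $w$ and gives $|v|\geq n-\varrho$.
\end{proof}

\section{The ideal $\cI$}\label{ideal}

\subsection{Hecke operators and half-spaces}
The following lemma says that $T_w$ moves half-spaces almost as $\lambda_w$ does.

\begin{lemma}\label{folding}
Let $D'\Subset D$ be half-spaces with $e\notin D$, and let $w^{-1}\in D'$. Then $T_w\ell^2(D^c)\subseteq\ell^2(wD'^c)$. If moreover $w^{-1}\in D''\Subset D'$, then $\|T_wP_{D^c}\|\leq\kappa^{d(e,D'')}$.
\end{lemma}

\begin{proof}
Let $w=s_1\cdots s_n$ be reduced and $u_k:=s_{k+1}\cdots s_n$. Then $T_w=\lambda_wL_1\cdots L_n$, where
\[
L_k:=\lambda_{u_k}^\ast(\lambda_{s_k}T_{s_k})\lambda_{u_k}=1+p_{s_k}\lambda_{t_k}P_{U_k},\qquad t_k:=u_k^{-1}s_ku_k,\quad U_k:=u_k^{-1}H_{s_k}.
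\]
Here $\|L_k\|\leq\kappa$. The $U_k$ are the $n$ half-spaces which contain $w^{-1}$ but not $e$, and the $t_k$ are their reflections.

Let $c(v):=\frac12(|v|+|w|-d(v,w^{-1}))$ be the number of walls separating $e$ from both $v$ and $w^{-1}$. By (W1), $c(t_kv)<c(v)$ for $v\in U_k$. Let $m$ be the number of walls separating $e$ from all of $D'$, and put $V:=\{v\mid c(v)<m\}$. Then every $L_k$ preserves $\ell^2(V)$, and clearly $V\subseteq D'^c$.

Also $D^c\subseteq V$. Indeed, for $v\in D^c$ a wall counted by $c(v)$ cuts $D^c$, so it does not cut $D'$. It is therefore one of the $m$ walls, and it is not the wall of $D'$. This proves the first claim.

The operator $L_k$ is the identity on $\ell^2(V)$ unless $U_k$ meets $D'^c$. In that case the wall of $U_k$ cuts $D'^c$, hence does not cut $D''$, hence separates $e$ from $D''$. This happens for at most $d(e,D'')$ indices $k$.
\end{proof}

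By \eqref{gate}, for $w\in G_n$ and $w'\in G_m$ we have
\begin{equation}\label{isometric}
T_{ww'}=T_wT_{w'},\qquad T_wP_X=\lambda_wP_X,\qquad P_YT_w=P_Y\lambda_w.
\end{equation}
Lemma \ref{folding} gives $T_{g_i}\ell^2(Y^c)\subseteq\ell^2(X_i)$. So for $w=w'g_i\in G_n$ the operator $T_wP_{Y^c}=\lambda_{w'}T_{g_i}P_{Y^c}$ has range in $\ell^2(w'X_i)$. The sets $w'X_i$ are pairwise disjoint, whence
\begin{equation}\label{small}
\Big\|\sum_{w\in G_n}T_wP_{Y^c}T_w^\ast\Big\|\leq C\qquad\text{for all }n.
\end{equation}

\subsection{Averaging}
Define completely positive maps on $\cB(\ell^2(W))$ by
\[
\Phi(x):=\tfrac12\sum_{i=1}^2T_{g_i}xT_{g_i}^\ast,\qquad\Phi_\ast(x):=\tfrac12\sum_{i=1}^2T_{g_i}^\ast xT_{g_i}.
\]
Then $\Phi^n(x)=2^{-n}\sum_{w\in G_n}T_wxT_w^\ast$, and every tracial functional $\sigma$ on $A$ satisfies $\sigma(\Phi^n(x))=\sigma(x\Phi_\ast^n(1))$ for $x\in A$.

\begin{lemma}\label{limit}
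The sequences $\Phi^n(1)$ and $\Phi^n_\ast(1)$ converge in norm to positive elements $h,h_\ast\in A$ with
\[
\tau(h)=\tau(h_\ast)=1,\qquad P_YhP_Y=P_Y,\qquad P_Xh_\ast P_X=P_X.
\]
If $c\in\mathbb{C}$ and $(x_w)_{w\in G_n}$ are operators with $P_Yx_wP_Y=cP_Y$, then
\begin{equation}\label{corner}
\Big\|2^{-n}\sum_{w\in G_n}T_wx_wT_w^\ast-c\,\Phi^n(1)\Big\|\leq C2^{-n/2}\max_w\|x_w\|.
\end{equation}
\end{lemma}

\begin{proof}
Put $a_n:=\|\Phi^n(1)\|$. If $P_Yy_wP_Y=0$, then $y_w=P_{Y^c}y_w+P_Yy_wP_{Y^c}$. So \eqref{rowcol} and \eqref{small} give
\begin{equation}\label{offdiag}
\Big\|2^{-n}\sum_{w\in G_n}T_wy_wT_w^\ast\Big\|\leq C2^{-n/2}a_n^{1/2}\max_w\|y_w\|.
\end{equation}
By \eqref{isometric}, $P_Y\Phi^n(1)P_Y=P_Y$. Taking $y_w=\Phi(1)-1$ we get
\[
\|\Phi^{n+1}(1)-\Phi^n(1)\|\leq C2^{-n/2}a_n^{1/2}.
\]
Hence $a_{n+1}^{1/2}\leq a_n^{1/2}+C2^{-n/2}$. So $(a_n)$ is bounded and $(\Phi^n(1))$ is a Cauchy sequence. We have $\tau(h)=1$ because $\tau(T_wT_w^\ast)=1$. For \eqref{corner} take $y_w=x_w-c$ in \eqref{offdiag}. The statements on $\Phi_\ast$ follow by symmetry.
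\end{proof}

Write $x\in\fA_0$ as a finite sum $\sum_uf_u\lambda_u$ with each $f_u$ in the span of the $P_U$, $U\in\mathcal{U}$. There are finitely many walls such that $f_e$ is constant on every set cut by none of them. Let $\Omega(x)$ be the finite set consisting of their reflections and of all $u$ with $f_u\neq0$. A half-space displaced by a reflection is not cut by its wall. Therefore, for a half-space $D$,
\begin{equation}\label{scalar}
P_DxP_D\in\mathbb{C}P_D\quad\text{if all elements of }\Omega(x)\setminus\{e\}\text{ displace }D.
\end{equation}

\begin{proposition}\label{averaging}
For all $x\in A$ we have, in norm,
\[
\Phi^n(x)\to\tau(xh_\ast)\,h\qquad\text{and}\qquad\Phi^n_\ast(x)\to\tau(xh)\,h_\ast.
\]
\end{proposition}

\begin{proof}
Since $\sup_n\|\Phi^n\|<\infty$, we may assume that $x\in\Cq$. By \eqref{isometric},
\[
P_Y\Phi^m(x)P_Y=2^{-m}\sum_{w\in G_m}\lambda_wP_{w^{-1}Y}\,x\,P_{w^{-1}Y}\lambda_w^\ast.
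\]
By Lemma \ref{free} and \eqref{scalar}, all but a proportion $o(1)$ of the summands are scalar multiples of $P_Y$. So $P_Y\Phi^m(x)P_Y-c_mP_Y\to0$ for a bounded sequence of scalars $c_m$. Take $m=\lfloor n/2\rfloor$ and write $\Phi^n(x)=\Phi^{n-m}(\Phi^m(x))$. Then \eqref{corner} shows that $\Phi^n(x)-c_mh\to0$. Applying $\tau$ gives $c_m=\tau(x\Phi_\ast^n(1))+o(1)\to\tau(xh_\ast)$. The second limit follows by symmetry.
\end{proof}

\begin{definition}
We denote by $\cI$ the ideal of $A$ generated by $h$, and by $z$ the central projection of $\cN$ for which the weak closure of $\cI$ is $(1-z)\cN$.
\end{definition}

\begin{theorem}\label{dichotomy}
Every ideal of $A$ either contains $\cI$ or annihilates it. Every positive tracial functional $\sigma$ on $A$ agrees on $\cI$ with $\sigma(h)\tau$. In particular, $\cI$ is simple and $(1-z)\cN$ is a factor.
\end{theorem}

\begin{proof}
We have $\Phi^n(h_\ast)\to\tau(h_\ast^2)h$ and $\Phi_\ast^n(h)\to\tau(h^2)h_\ast$, so $h_\ast$ also generates $\cI$. Let $\mathcal{J}$ be an ideal. If $\tau(xh_\ast)\neq0$ for some $x\in\mathcal{J}$, then $h\in\mathcal{J}$ by Proposition \ref{averaging}. Otherwise $\mathcal{J}h_\ast=0$ by faithfulness of $\tau$, and so $\mathcal{J}\cI=0$. As ideals of $\cI$ are ideals of $A$, it follows that $\cI$ is simple.

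For $x\in A$ we have
\[
\sigma(xh_\ast)=\lim_n\sigma(x\Phi_\ast^n(1))=\lim_n\sigma(\Phi^n(x))=\sigma(h)\,\tau(xh_\ast).
\]
By traciality, $\sigma$ and $\sigma(h)\tau$ agree on $Ah_\ast A$, and hence on $\cI$. Apply this to $\sigma=\tau(c\,\cdot)$, where $c\leq1-z$ is a central projection of $\cN$. By normality $c$ is a scalar multiple of $1-z$.
\end{proof}

\subsection{The growth series}
For $\eta\in\ell^2(W)$, the identity $P_YhP_Y=P_Y$ gives
\[
\|P_Y\eta\|=\|h^{1/2}P_Y\eta\|\leq\|h^{1/2}\eta\|+\|h\|^{1/2}\|P_{Y^c}\eta\|.
\]
Hence $1\leq2h+CP_{Y^c}$. For good $w$, Lemma \ref{folding} applied to $D_2\Subset D_1\Subset Y$ gives $T_wP_{Y^c}T_w^\ast\leq CP_{\Sh(w)}$. Together with \eqref{compare} this yields the key inequality
\begin{equation}\label{key}
T_wT_w^\ast\leq C\big(T_{\hat w}hT_{\hat w}^\ast+P_{\Sh(\hat w)}\big)\qquad\text{for all }w\in W.
\end{equation}
Summing over a sphere and using \eqref{overlap}, we find $y_n\in\cI$ with
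\begin{equation}\label{spheres}
K_n\leq y_n+CP_{\geq n-\varrho}.
\end{equation}
In particular, the images of the $K_n$ in $\cQ:=A/\cI$ form a bounded sequence.

\begin{proposition}\label{threshold}
One has $\cI=A$ if and only if $q\notin\Rb$, and $z=0$ if and only if $q\notin\cR'$.
\end{proposition}

\begin{proof}
Put $a_n:=\sum_{|w|=n}q_w$, so that $a_n\leq K_n$ by \eqref{compare}. If $\cQ\neq0$, then $(a_n)$ is bounded, and $q\in\Rb$ by \eqref{regions}. If $z\neq0$, then \eqref{spheres} and $y_nz=0$ give
\[
a_n\tau(z)\leq\langle K_nz\delta_e,z\delta_e\rangle\leq C\|P_{\geq n-\varrho}z\delta_e\|^2\to0.
\]
Since $a_{n+m}\leq a_na_m$, the sequence $(a_n)$ then decays exponentially, and $q\in\cR'$.

Conversely, if $\cI=A$ then $A$ is simple, and if $z=0$ then $\cN$ is a factor. By Lemma \ref{character} this excludes $q\in\Rb$ and $q\in\cR'$, respectively.
\end{proof}

\section{Ideals, traces and the center}\label{center}

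The main task of this section is to show that $\cQ$ is finite-dimensional. We may assume that $\cQ\neq0$. We keep writing $T_w$ and $K_n$ for their images in $\cQ$ and in its representations.

\subsection{Densities}
For a wall $\mathfrak{w}$, let $\Hull(\mathfrak{w})$ be the intersection of all half-spaces which contain $e$ and all vertices of $\mathfrak{w}$. It is a convex set.

\begin{lemma}\label{negligible}
Let $N$ be a bounded neighborhood of $\Hull(\mathfrak{w})$. Then the finite partial sums of $\sum_{u\in N}T_uT_u^\ast$ are bounded in $\cQ$.
\end{lemma}

\begin{proof}
By \eqref{compare} we may take $N=\Hull(\mathfrak{w})$. Since $r_0D_3^c\subseteq Y$, there are $f_1,f_2,f_3\in G_2^{-1}r_0$ such that the half-spaces $f_jD_3^c$ are pairwise strongly separated.

Let $u\in N$. At most one of the sets $uf_jD_3^c$ contains $e$. At most one contains a vertex of $\mathfrak{w}$, because such a half-space is either cut or bounded by $\mathfrak{w}$. So there is $j$ such that $w(u):=uf_j$ satisfies $N\subseteq w(u)D_3$. In particular $w(u)$ is good. By \eqref{compare} and \eqref{key}, $T_uT_u^\ast\leq y+CP_{\Sh(w(u))}$ for some $y\in\cI$.

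It remains to bound the number of $u\in N$ for which $\Sh(w(u))$ contains a given $v$. Fix a point $x\in N$ nearest to $v$ and a geodesic from $x$ to $v$. By Lemma \ref{bottleneck} it has a vertex $o$ with $d(o,u)\leq R':=R+\max_j|f_j|$. Then $d(o,x)=d(o,N)\leq R'$, so $u$ lies in the ball of radius $2R'$ around $x$.
\end{proof}

\begin{definition}
Let $\cQ\to\cM$ be a unital $\ast$-homomorphism into a von Neumann algebra, which makes $\cM$ an $A$-bimodule. A \emph{density} is a bounded $A$-bimodule map $\Theta\colon\fA\to\cM$ such that $\Theta(P_U)\geq0$ for all $U\in\mathcal{U}$, and $\Theta(P_U)=0$ for finite $U$.
\end{definition}

A density vanishes on $\cI$, and $\Theta(1)$ commutes with the image of $\cQ$. Densities are positive maps. Indeed, each $y\in\fA_0$ has the form $\sum_UP_Ua_U$, where $U$ runs through a finite partition of $W$ in $\mathcal{U}$ and $a_U\in\Cq$. Then $\Theta(y^\ast y)=\sum_Ua_U^\ast\Theta(P_U)a_U\geq0$.

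\begin{proposition}\label{unique}
A linear combination of densities which vanishes at $1$ is zero.
\end{proposition}

\begin{proof}
By passing to real and imaginary parts, it suffices to show that two densities with $\Theta_1(1)=\Theta_2(1)=:Z$ coincide. Let $U\in\mathcal{U}$ be a Boolean combination of the half-spaces of finitely many walls $\mathfrak{w}$. Let $N$ be the set of elements within distance $\varrho$ of one of the sets $\Hull(\mathfrak{w})$.

Let $u\notin N$. We claim that none of these walls cuts $\Cone(u)\cup\Sh(\hat u)$. If $\Cone(u)$ contained a vertex of $\mathfrak{w}$, then $u$ would lie on a geodesic from $e$ to it, and so in $\Hull(\mathfrak{w})$. If $\Sh(\hat u)$ contained a vertex of $\mathfrak{w}$, then $\hat u$ would be within distance $R$ of such a geodesic by Lemma \ref{bottleneck}. Finally, $\mathfrak{w}$ does not separate $u$ from $\hat u$, since $d(u,\hat u)\leq|r_0|$. This proves the claim. So $\Cone(u)\cup\Sh(\hat u)$ lies in $U$ if $u\in U$, and in $U^c$ otherwise.

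Let $K_n'$ and $K_n''$ be the sums of $T_uT_u^\ast$ over the elements of length $n$ in $U\setminus N$ and in $N$, respectively. By \eqref{cones}, \eqref{key} and \eqref{overlap},
\[
P_UP_{\geq n}\leq K_n'+K_n'',\qquad K_n'\leq y+C_0P_U,
\]
where $y\in\cI$ and where $C_0>1$ depends neither on $U$ nor on $n$. Hence
\[
\Theta_1(P_U)\leq ZK_n'+ZK_n''=\Theta_2(K_n')+ZK_n''\leq C_0\Theta_2(P_U)+ZK_n''.
\]
By Lemma \ref{negligible}, $K_n''\to0$ strongly in $\cM$. So $\Theta_1(P_U)\leq C_0\Theta_2(P_U)$, and by symmetry $\Theta_2(P_U)\leq C_0\Theta_1(P_U)$.

It follows that $\Theta_1-C_0^{-1}\Theta_2$ and $\Theta_2-C_0^{-1}\Theta_2$ are densities. Their difference is $\Theta_1-\Theta_2$, and their common value at $1$ is $(1-C_0^{-1})Z$. Iterating, we get $\|\Theta_1(P_U)-\Theta_2(P_U)\|\leq(1-C_0^{-1})^k\|Z\|$ for all $k$. Thus $\Theta_1=\Theta_2$.
\end{proof}

\subsection{Derivations}
For $0<t<1$ and $s\in S$ define elements of $\cQ$ by
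\[
F_t:=\sum_{w\in W}t^{|w|}T_wT_w^\ast,\qquad M_{t,s}:=\sum_{w\notin H_s}t^{|w|}T_wT_w^\ast.
\]
Then $0\leq M_{t,s}\leq F_t\leq C(1-t)^{-1}$ and $F_t=M_{t,s}+tT_sM_{t,s}T_s$. The relation $T_s^2=1+p_sT_s$ shows that
\begin{equation}\label{commute}
x+T_sxT_s\ \text{ commutes with }T_s\text{ for every }x.
\end{equation}
Since $F_t-(1-t)M_{t,s}=t(M_{t,s}+T_sM_{t,s}T_s)$, we obtain
\begin{equation}\label{flux}
[T_s,F_t]=(1-t)[T_s,M_{t,s}].
\end{equation}

Let $\cQ\to\mathcal{C}$ be a unital $\ast$-homomorphism into a C$^\ast$-algebra, and let $\partial\colon\Cq\to\mathcal{C}$ be a derivation. Fix a reduced expression for each $w$ of length $n$. The Leibniz rule writes $\partial(T_w)$ as a sum of $n$ terms $T_{w'}\partial(T_s)T_{w''}$, one for each value of $|w'|$, and each triple $(w',s,w'')$ determines $w$. As the $K_n$ are bounded in $\cQ$, the triangle inequality for rows gives
\begin{equation}\label{leibniz}
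\Big\|\sum_{|w|=n}\partial(T_w)\partial(T_w)^\ast\Big\|^{1/2}\leq Cn\max_s\|\partial(T_s)\|.
\end{equation}

\begin{proposition}\label{inner}
Suppose that $P\in\mathcal{C}$ is a projection commuting with the image of $\cQ$, that $PK_n\geq P$ for all $n$, and that $\partial$ takes values in $\mathcal{C}P$. Then for every $\varepsilon>0$ there is $y\in\mathcal{C}$ with $\|\partial(T_s)-[T_s,y]\|<\varepsilon$ for all $s\in S$.
\end{proposition}

\begin{proof}
Put $\cM:=\mathcal{C}^{\ast\ast}$, and let $\mathcal{D}\subseteq\cM$ be the relative commutant of the image of $\cQ$. Let $\mathcal{Z}\subseteq\cM^S$ be the weak-$\ast$ closure of $\{([T_s,y])_s\mid y\in\mathcal{C}\}$. It is a $\mathcal{D}$-bimodule. By the Hahn--Banach theorem it suffices to show that $(\partial(T_s))_s\in\mathcal{Z}$. All limits below are weak-$\ast$ limits along a fixed ultrafilter with $t\to1$.

For $c\in\mathbb{C}$ put $x_w:=T_w+c(1-t)\partial(T_w)$, and consider the row
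\[
J_t:=\sqrt{1-t}\,\big(t^{|w|/2}x_w\big)_{w\in W}.
\]
By \eqref{leibniz} it is bounded uniformly in $t$. The $w$-entry of $J_t(1\otimes T_s)-T_sJ_t$ is
\[
\sqrt{1-t}\,\Big(\big(t^{|sw|/2}-t^{|w|/2}\big)x_{sw}+c(1-t)t^{|w|/2}\partial(T_s)T_w\Big),
\]
so this row has norm $O(1-t)$. Hence $\Theta_c(y):=\lim J_t(1\otimes y)J_t^\ast$ defines a density. Put $\Theta:=\Theta_0$ and $\Xi:=\frac14\sum_{c^4=1}\bar c\,\Theta_c$. Then
\[
\Theta(P_U)=\lim(1-t)\sum_{w\in U}t^{|w|}T_wT_w^\ast,\qquad\Xi(P_U)=\lim(1-t)^2\sum_{w\in U}t^{|w|}\partial(T_w)T_w^\ast.
\]

The elements $Z:=\Theta(1)$ and $Z':=\Xi(1)$ lie in $\mathcal{D}$. If $\Theta'$ is a density and $d\in\mathcal{D}$, then $d\,\Theta'(\cdot)d^\ast$ is a density. So by polarization the span of the densities is a $\mathcal{D}$-bimodule. Proposition \ref{unique} now gives $\Xi(\cdot)Z=Z'\Theta(\cdot)$. With $Q_s:=1-P_{H_s}$, this and \eqref{flux} show that
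\begin{equation}\label{one}
\big([T_s,\Xi(Q_s)]Z\big)_s=Z'\big([T_s,\Theta(Q_s)]\big)_s=Z'\lim\big([T_s,F_t]\big)_s\in\mathcal{Z}.
\end{equation}

Define $F_t'$ and $M'_{t,s}$ like $F_t$ and $M_{t,s}$, with $\partial(T_w)T_w^\ast$ in place of $T_wT_w^\ast$. Then
\[
F_t'-(1-t)M'_{t,s}=t\big(M'_{t,s}+T_sM'_{t,s}T_s\big)+t\,\partial(T_s)M_{t,s}T_s.
\]
Using \eqref{commute} and $T_s\partial(T_s)+\partial(T_s)T_s=p_s\partial(T_s)$, we get
\[
[T_s,F_t'-(1-t)M'_{t,s}]=-t\,\partial(T_s)\big(M_{t,s}+T_sM_{t,s}T_s\big)=-\partial(T_s)\big(F_t-(1-t)M_{t,s}\big).
\]
Multiplying by $1-t$ and passing to the limit gives
\[
\big(\partial(T_s)Z-[T_s,\Xi(Q_s)]\big)_s=-\lim\big([T_s,(1-t)F_t']\big)_s\in\mathcal{Z}.
\]
Together with \eqref{one} this shows that $(\partial(T_s)Z^2)_s\in\mathcal{Z}$. Finally, $Z$ commutes with $P$ and $PZ\geq P$. Multiplying on the right by the inverse of $PZ^2$ in $P\mathcal{D}P$ finishes the proof.
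\end{proof}

\subsection{The structure theorem}

\begin{theorem}\label{finite}
The C$^\ast$-algebra $\cQ$ is finite-dimensional.
\end{theorem}

\begin{proof}
Let $\mathfrak{m}$ be a maximal ideal of $\cQ$, and let $\pi$ be an irreducible representation on $\cH$ with kernel $\mathfrak{m}$. Let $\pi'$ be any representation of $\cQ$ on a Hilbert space $\cH'$. For $x\in\cB(\cH,\cH')$ put $\delta(x):=\max_s\|\pi'(T_s)x-x\pi(T_s)\|$. We claim that
\begin{equation}\label{gap}
\operatorname{dist}\big(x,\operatorname{Hom}_{\cQ}(\cH,\cH')\big)\leq C\delta(x),
\end{equation}
with $C$ independent of $x$. We view $x$ as an operator on $\cH'\oplus\cH$.

\emph{Case 1: $\|\pi(F_t)\|\to\infty$ as $t\to1$.} The elements $\pi(F_t)/\|\pi(F_t)\|$ define a non-zero positive element $f$ of an ultrapower of $\pi(\cQ)$. By \eqref{flux} it commutes with $\pi(\cQ)$. From
\[
F_t\leq\sum_{k<n}K_k+\sum_{|u|=n}T_uF_tT_u^\ast
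\]
we get $f\leq\pi(K_n)f$, so $(1-\pi(K_n))_+f=0$. The annihilator of $f$ in the simple algebra $\pi(\cQ)$ is zero. Hence $\pi(K_n)\geq1$ for all $n$.

Let $\mathcal{C}$ be the $\ell^\infty$-product of copies of $\cB(\cH'\oplus\cH)$, indexed by all $x\in\cB(\cH,\cH')$ with $\delta(x)=1$. Apply Proposition \ref{inner} to $\partial(a):=([a,x])_x$, with $P$ the projection onto $\cH$ and $\varepsilon=\frac12$. After compressing to the corner $\cB(\cH,\cH')$ and rescaling, we find for every $x$ some $y$ with $\|y\|\leq C\delta(x)$ and $\delta(x-y)\leq\delta(x)/2$. Iteration gives \eqref{gap}.

\emph{Case 2: $\pi(F_t)$ is bounded.} For $x\in\cB(\cH)$ the sum $\sum_w\pi(T_w)x\pi(T_w)^\ast$ converges weakly, and by \eqref{commute} it is a scalar. Let $c_1\geq1$ be its value for $x=1$. Taking $x$ of rank one, and using the symmetry $w\mapsto w^{-1}$, we find $c_2>0$ with
\[
\sum_w|\langle\pi(T_w)\eta,\eta'\rangle|^2=c_2\|\eta\|^2\|\eta'\|^2\qquad\text{for all }\eta,\eta'\in\cH.
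\]
Summing over an orthonormal basis gives $c_2\dim\cH=c_1$, so $\dim\cH<\infty$. Hence $\|\pi(K_n)\|\to0$, and the decay is exponential because $\pi(K_{n+m})\leq\|\pi(K_m)\|\pi(K_n)$.

For $x\in\cB(\cH,\cH')$ the sum $\Sigma(x):=\sum_w\pi'(T_w)x\pi(T_w)^\ast$ therefore converges, and it is an intertwiner by \eqref{commute}. By \eqref{rowcol}, and \eqref{leibniz} for the derivation $[\,\cdot\,,x]$,
\[
\|\Sigma(x)-c_1x\|\leq C\delta(x)\sum_nn\|\pi(K_n)\|^{1/2}.
\]
This proves \eqref{gap} in the second case.

Now take $\pi'=\pi$. If $\cH$ were infinite-dimensional, a quasicentral approximate unit $(x_i)$ of the compact operators \cite{Arveson} would satisfy $\delta(x_i)\to0$ and $\operatorname{dist}(x_i,\mathbb{C}1)\geq\|x_i\|/2\to\frac12$. This contradicts \eqref{gap}. So $\pi(\cQ)$ is a matrix algebra.

Next let $\pi'$ be the sum of representatives of all other classes of irreducible representations, and suppose that $\ker\pi'\subseteq\mathfrak{m}$. The pure state given by a unit vector $\eta\in\cH$ is then a weak-$\ast$ limit of states given by unit vectors $\eta_i\in\cH'$ (see \cite[Proposition 3.4.1]{Dixmier}). Choose $b_j\in\cQ$ such that the vectors $\pi(b_j)\eta$ form an orthonormal basis, and define $x_i$ by $x_i\pi(b_j)\eta:=\pi'(b_j)\eta_i$. Then $\|x_i\|\to1$ and $\delta(x_i)\to0$. As there is no non-zero intertwiner, this contradicts \eqref{gap}.

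So $\ker\pi'\not\subseteq\mathfrak{m}$. Since $\ker\pi'\cap\mathfrak{m}=0$, we get $\cQ=\mathfrak{m}\oplus\ker\pi'$. Thus every maximal ideal of $\cQ$ is complemented by a finite-dimensional ideal. The algebraic sum of these complements lies in no maximal ideal, so it contains $1$. Hence finitely many of them span $\cQ$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Put $M:=(1-z)\cN$ and $F:=z\cN$. The algebra $zA$ is a quotient of $\cQ$ and is weakly dense in $F$. So $F=zA$ is finite-dimensional by Theorem \ref{finite}. The finite factor $M$ is then infinite-dimensional, hence of type II$_1$. With Proposition \ref{threshold} this proves (1).

The projection $z$ has finite rank and $\sum_n\tau(zK_n)=\sum_w\langle z\delta_w,\delta_w\rangle<\infty$. So $\|zK_n\|\to0$. By \eqref{cones} the element $(1-K_n)_+\in A$ is a compact operator. Since $M$ contains no non-zero compact operator, $(1-K_n)_+=z(1-K_n)_+\to z$ in norm. Hence $z\in A$, which gives (2).

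An ideal that annihilates $\cI$ lies in $F$, so (3) follows from Theorems \ref{dichotomy} and \ref{finite}. For (4), let $\sigma$ be a tracial state and $(e_i)$ an approximate unit of $\cI$. For positive $x\in A$,
\[
\sigma(x)\geq\lim_i\sigma(xe_i)=\sigma(h)\lim_i\tau(xe_i)=\sigma(h)\,\tau((1-z)x).
\]
So $\sigma$ is the sum of $\sigma(h)\tau((1-z)\,\cdot)$ and a positive trace that vanishes on $\cI$. This decomposition is unique, and (4) follows.
\end{proof}

\section{Simplicity of Hecke C$^\ast$-algebras}\label{simplicity}

\subsection{Selflessness}\label{selfless}
We refer to \cite{Robert} and \cite{Ozawa} for the definitions of selflessness and complete selflessness, and use only the following two facts. First, a selfless C$^\ast$-algebra with a faithful trace is simple and has stable rank one and strict comparison \cite[Theorem 3.1]{Robert}. Second, we use Ozawa's criterion \cite[Theorem 13]{Ozawa}, in the form of \cite[Theorem C]{KP}. It says that $(A,\tau)$ is completely selfless if there is a bounded sequence $(\ell_k)$ in $\cB(\ell^2(W))$ such that, for all $x\in A$,
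\begin{equation}\label{criterion}
\ell_k+\ell_k^\ast\in A,\qquad\|\ell_k^\ast x\ell_k-\tau(x)1\|\to0,\qquad\|\ell_k^\ast x\delta_e\|\to0.
\end{equation}

\begin{proposition}\label{selflessprop}
If $\cI=A$, then $(A,\tau)$ is completely selfless.
\end{proposition}

\begin{proof}
We begin with two observations. First, $\|T_w\|\leq Cn$ for $w\in G_n$, $n\geq1$. Indeed, for $w=w'g_i$ we have $T_wT_w^\ast-T_{w'}T_{w'}^\ast=T_{w'}yT_{w'}^\ast$, where $y=T_{g_i}T_{g_i}^\ast-1$ satisfies $P_YyP_Y=0$. By \eqref{small} this difference has norm at most $C\|T_{w'}\|$, so $\|T_w\|\leq\|T_{w'}\|+C$.

Second, let $r\in X_1$ be the reflection of $X_1$. Lemma \ref{folding} gives $T_r\ell^2(X^c)\subseteq\ell^2(X_1)$, and \eqref{gate} gives $T_rP_Y=\lambda_rP_Y$. So $V:=P_XT_r-\frac12P_XT_rP_X$ satisfies
\[
V=P_XV,\qquad V+V^\ast=T_r,\qquad P_YV^\ast VP_Y=P_Y.
\]

Fix $\varepsilon>0$ and a finite set $\mathcal{F}\subseteq\Cq$ containing $1$. As $h$ generates $A$ as an ideal, there are $b_1,\dots,b_p\in\Cq$ such that $k:=\sum_ib_ihb_i^\ast$ satisfies $\|k-1\|<\varepsilon$. Let $\Omega$ be the union of the sets $\Omega(b_i^\ast xb_j)$ over all $i,j$ and all $x\in\mathcal{F}$.

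Let $n$ be large. The set $G_n^{-1}\Omega G_n$ has at most $4^n\#\Omega$ elements. By Lemma \ref{free} there is $m_0\in G_{n'}$, with $n'=O(n)$, such that all its non-trivial elements displace $m_0X$. Put $\Lambda:=\{1,\dots,p\}\times G_n$. Choose pairwise distinct labels $l_{\alpha\beta}\in G_{n''}$ for $\alpha,\beta\in\Lambda$, with $n''=O(n)$. For $\alpha=(i,a)$ write $b_\alpha:=b_i$ and $w_{\alpha\beta}:=a\,m_0\,l_{\alpha\beta}$. Define
\[
\ell:=2^{-n}\sum_{\alpha,\beta\in\Lambda}b_\alpha T_{w_{\alpha\beta}}V\,T_{w_{\beta\alpha}}^\ast b_\beta^\ast.
\]
Then $\ell+\ell^\ast\in A$, since $V+V^\ast=T_r$. Note that $T_{w_{\alpha\beta}}V=\lambda_{w_{\alpha\beta}}P_XV$, and that all elements of $w_{\alpha\beta}X$ have length at least $n$. So $\ell^\ast x\delta_e=0$ for $x\in\mathcal{F}$ once $n$ is large.

For $x\in\mathcal{F}$, $\alpha=(i,a)$ and $\alpha'=(i',a')$ consider
\[
P_X\lambda_{w_{\alpha\beta}}^\ast\,b_\alpha^\ast xb_{\alpha'}\,\lambda_{w_{\alpha'\beta'}}P_X.
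\]
A term $f_u\lambda_u$ of $b_\alpha^\ast xb_{\alpha'}$ contributes only if $uw_{\alpha'\beta'}X$ meets $w_{\alpha\beta}X$. By the choice of $m_0$ this forces $a^{-1}ua'=e$. It then forces $l_{\alpha\beta}=l_{\alpha'\beta'}$, that is, $(\alpha,\beta)=(\alpha',\beta')$. In that case \eqref{scalar}, applied to $am_0X$, shows that the operator equals $c_\alpha P_X$, where
\[
c_\alpha=\langle T_a^\ast b_i^\ast xb_iT_a\delta_v,\delta_v\rangle\qquad\text{for any fixed }v\in m_0X.
\]
By \eqref{isometric} the $c_\alpha$ are bounded uniformly in $n$. By Proposition \ref{averaging} and $P_Xh_\ast P_X=P_X$,
\[
2^{-n}\sum_\alpha c_\alpha=\sum_i\langle\Phi_\ast^n(b_i^\ast xb_i)\delta_v,\delta_v\rangle\to\sum_i\tau(b_i^\ast xb_ih)=\tau(xk)\qquad(n\to\infty).
\]

We have shown that
\[
\ell^\ast x\ell=2^{-n}\sum_\alpha c_\alpha\sum_{j=1}^pb_j\Big(2^{-n}\sum_{a\in G_n}T_a\,y_{\alpha,j,a}\,T_a^\ast\Big)b_j^\ast,
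\]
where $y_{\alpha,j,a}=T_mV^\ast VT_m^\ast$ with $m=m_0l_{(j,a)\alpha}$. These operators have norm $O(n^2)$ and satisfy $P_Yy_{\alpha,j,a}P_Y=P_Y$. By \eqref{corner}, each bracket equals $\Phi^n(1)+O(n^22^{-n/2})$. Hence $\ell^\ast x\ell\to\tau(xk)k$ as $n\to\infty$. Letting $\varepsilon\to0$ and letting $\mathcal{F}$ exhaust the basis $(T_w)_{w\in W}$, we obtain a sequence as in \eqref{criterion}. It is bounded because $1\in\mathcal{F}$.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem A]
Assume (1). By \eqref{regions}, $W$ does not have polynomial growth, so it is of indefinite type. Proposition \ref{threshold} gives $\cI=A$. Then (2) and (3) follow from Theorem \ref{dichotomy}, and (5) from Proposition \ref{selflessprop}.

The implication from (5) to (2) and the last sentence of the theorem are \cite[Theorem 3.1]{Robert}. Each of (2) and (3) implies (4), because $A\neq\mathbb{C}$ and $\tau$ is faithful. Finally, (4) implies (1) by Lemma \ref{character}.
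\end{proof}

\begin{corollary}\label{general}
Let $(W,S)$ be an arbitrary Coxeter system. Call a finite set $J\subseteq S$ \emph{large} if $(q_s)_{s\in J}$ lies outside the set $\Rb$ of $(W_J,J)$. If every irreducible component of $S$ contains a large set, then $C^\ast_{r,q}(W)$ is simple with a unique tracial state. Otherwise it has neither property.
\end{corollary}

\begin{proof}
Let $A_J$ be the Hecke C$^\ast$-algebra of $(W_J,J)$. Then $A$ is the inductive limit of the $A_J$ over finite $J$, and $A_{J\sqcup J'}=A_J\otimes A_{J'}$ if $J$ and $J'$ commute (see \cite[Section 1]{Klisse}). By \eqref{regions}, finite supersets of large sets are large.

If every component contains a large set, then every finite subset of $S$ lies in a finite set $J$ all of whose irreducible components are large. By Theorem A, $A_J$ is a minimal tensor product of simple C$^\ast$-algebras with unique tracial states. So it is simple with a unique tracial state, and both properties pass to the inductive limit.

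If a component $S_0$ contains no large set, then the characters of Lemma \ref{character} for the finite subsets of $S_0$ define a character $\chi$ of $A_{S_0}$. On $A=A_{S_0}\otimes A_{S\setminus S_0}$, the map $\chi\otimes\mathrm{id}$ has a non-trivial kernel, and $\chi\otimes\tau$ is a tracial state different from $\tau$.
\end{proof}

We close by showing that matrix algebras do occur in Theorem B.

\begin{example}\label{example}
Let $S=\{s,t,u\}$ with $m_{st}=3$ and $m_{su}=m_{tu}=\infty$. Let $\pi$ be the two-dimensional irreducible $\ast$-representation of the Hecke algebra of $\langle s,t\rangle$, and extend it to $\Cq$ by $\pi(T_u):=q_u^{1/2}$. Put $c:=\sum_{x\in\langle s,t\rangle}\|\pi(T_x)\|^2$. If $q_u<1/c$, then
\[
\sum_{w\in W}\|\pi(T_w)\|^2\leq\sum_{k\geq0}q_u^kc^{k+1}<\infty.
\]
For a fixed $\eta\neq0$, the map $\eta'\mapsto\sum_w\langle\eta',\pi(T_w)\eta\rangle\delta_w$ then embeds $\pi$ into $\ell^2(W)$. Hence $F$ has a summand $M_2(\mathbb{C})$.
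\end{example}

\end{document}
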